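\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{tikz}

\title{Near Neighbors and Partial Match Beyond the Hashing Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{reduction}[theorem]{Reduction}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,\, #2\rangle}

\begin{document}

\maketitle

\begin{abstract}
We show that the speed-ups which the polynomial method gives for large
batches of high-dimensional queries can be obtained for a single
query. With space and preprocessing time $n^{1+\eta}$, for any constant
$\eta>0$, we obtain on the word RAM:
\begin{itemize}
\item query time $n^{1-\eps^{1/3+o(1)}}$ for $(1+\eps)$-approximate
  near neighbor in $\ell_1$ and $\ell_2$, as $\eps\to0$. Previous
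  structures of fixed polynomial size need time $n^{1-O(\eps)}$, which
  is known to be optimal for hashing.

\item query time $n^{1-1/(\lg c)^{1+o(1)}}$ for partial match in
  dimension $c\lg n$. The previous bound was $n^{1-1/O(c\lg c)}$.
\end{itemize}
Up to the $o(1)$ terms, these match the per-query cost of the offline
algorithms of Alman, Chan and Williams, and of Abboud, Williams and Yu.

Both results reduce to one primitive: a matrix can be stored so that
its product with a Boolean vector is recovered from $1+o(1)$ table
lookups per row, at addresses much shorter than the vector. As a
by-product, we show that nonlinear data structures can be polynomially
better than linear ones for linear problems.
\end{abstract}

\section{Introduction}

In a high-dimensional search problem, we preprocess $n$ points and then
receive queries one at a time. Each query can be answered by a scan of
all the points, or by a lookup in a table of all possible answers. The
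central question is how much of the scan can be avoided when only
polynomial space is available.

P\v{a}tra\c{s}cu~\cite{Pat} traced most cell-probe lower bounds for
such problems to lopsided set disjointness. With $t$ probes, partial
match in dimension $d$ needs space $2^{\Omega(d/t)}$, and
$(1+\eps)$-approximate near neighbor needs space
$n^{\Omega(1/(\eps^2t))}$~\cite{AIP}. These bounds are silent once $t$
exceeds the length of the query. What we know about larger $t$ comes
mostly from algorithms, which are of two kinds.

\paragraph{Partitions of space.}
Online data structures place the points in buckets, and a query
inspects some of the buckets. For near neighbor, this is
locality-sensitive hashing and its data-dependent
refinements~\cite{HIM,AR,ALRW}. With space $n^{1+\eta}$, for fixed
$\eta$, the query exponent is $1-\Theta(\eps\sqrt{\eta}+\eps^2)$.
Andoni, Laarhoven, Razenshteyn and Waingarten~\cite{ALRW} proved this
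trade-off optimal in a model that captures hashing. Function inversion
improves its low-space end~\cite{McC}, but the exponent remains
$1-O(\eps)$.

For partial match in dimension $d=c\lg n$, the best exponent we are
aware of is $1-1/O(c\lg c)$, due to Chan~\cite{Chan}; see also
\cite{CIP,AJW,GGKS}. This bound becomes trivial at $d=\lg^2 n$.

\paragraph{Polynomials.}
Much better bounds are known when $n$ queries are given together. One
splits the points into groups, represents each group by a low-degree
polynomial, and evaluates all polynomials at all queries by fast matrix
multiplication. For near neighbor, the cost per query is
$n^{1-\Omega(\sqrt\eps)}$ by Valiant~\cite{Val}, improved to
$n^{1-\widetilde\Omega(\eps^{1/3})}$ by Alman, Chan and
Williams~\cite{ACW}. For partial match it is $n^{1-1/O(\lg c)}$, by
Abboud, Williams and Yu~\cite{AWY}.

\bigskip

The second approach appears to depend on the batch. The polynomials
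have more coefficients than there are points, so a single query cannot
afford to read them. We show that it does not have to. After
preprocessing, all the polynomials can be evaluated at one point in
roughly the time needed to write down their values.
Figure~\ref{fig:map} shows how our results follow, and
Appendix~\ref{app:catalog} defines the problems.

\begin{figure}[t]
\centering
\begin{tikzpicture}
\node (s) at (2,2.4) {lookup schemes};
\node (p) at (0,1.2) {online polynomial evaluation};
\node (l) at (5,1.2) {\bf linear problems};
\node (a) at (-2,0) {\bf near neighbor};
\node (m) at (2,0) {\bf partial match};
\draw[->] (s) -- (p); \draw[->] (s) -- (l);
\draw[->] (p) -- (a); \draw[->] (p) -- (m);
\end{tikzpicture}
\caption{An arrow leads from a construction to a problem that it solves.}
\label{fig:map}
\end{figure}

\subsection{New Results}

\paragraph{Approximate near neighbor.}
In \S\ref{sec:ann}, we prove:

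\begin{theorem}\label{thm:ann}
Fix $\eta,\zeta>0$. For every sufficiently small constant $\eps>0$,
there is a randomized data structure for $(1+\eps)$-approximate near
neighbor in $\ell_1^d$ or $\ell_2^d$ with space $O(dn+n^{1+\eta})$,
preprocessing time $O(dn^{1+\eta})$, and expected query time
$O\big(d\cdot n^{1-\eps^{1/3+\zeta}}\big)$. Each query succeeds with
probability $1-o(1)$.
\end{theorem}

To our knowledge, this is the first structure of fixed polynomial size
whose saving in the exponent is asymptotically larger than $\eps$. In
particular, the lower bound for hashing in \cite{ALRW} does not extend
to the cell-probe model, or even to the RAM.

\paragraph{Partial match.}
In \S\ref{sec:pm}, we improve the dependence on the dimension almost
exponentially:

\begin{theorem}\label{thm:pm}
Fix $\eta,\zeta>0$. There is a constant $c_0$ such that, for
$c_0\le c\le 2^{\lg^{1/3}n}$, partial match in dimension $c\lg n$ has a
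randomized data structure with space and preprocessing time
$O(n^{1+\eta})$, and expected query time
$O\big(n^{1-1/\lg^{1+\zeta}c}\big)$. Each query succeeds with
probability at least $1-1/n$.
\end{theorem}

Thus, in any polylogarithmic dimension, a query saves a factor
$n^{1/(\lg\lg n)^{1+o(1)}}$ over the scan.

Asking $n$ queries turns either theorem into an offline algorithm, so a
negative $\zeta$ would improve on \cite{ACW} or \cite{AWY}. We do not
refute the curse of dimensionality as formulated in \cite{Pat}, which
concerns a saving in the exponent that is independent of $c$. With
polynomial preprocessing, a saving independent of $c$ or of $\eps$
would contradict the strong exponential time hypothesis~\cite{Wil,Rub}.

\paragraph{Linear problems.}
It has been conjectured that nonlinear preprocessing cannot help much
when all queries are linear functions of the data; see \cite{JS,DGW}.
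In \S\ref{sec:linear}, we show that it helps by a polynomial factor for
almost every such problem with $n^2$ queries:

\begin{theorem}\label{thm:linear}
There is a constant $\kappa>0$ such that, for every
$A\in\F_2^{n^2\times n}$, a vector $x\in\F_2^n$ can be stored in
$O(n^{2-\kappa})$ bits so that any entry of $Ax$ is found with
$O(n^{1-\kappa})$ nonadaptive bit probes. For almost all $A$, a linear
data structure with at most $n^2/2$ bits needs $\Omega(n/\lg n)$
probes.
\end{theorem}

\subsection{Upper Bounds for Polynomial Evaluation}

Theorems~\ref{thm:ann} and~\ref{thm:pm} follow from the next result.
Polynomials are multilinear and are given by their coefficients. We
count field operations and ordinary RAM steps.

\begin{theorem}\label{thm:eval}
Fix $\zeta>0$, and let $s$ be a sufficiently large integer. Put
\[
(\lambda,j)=\big(\lg^{1+\zeta}s,\ \lceil\lg s\rceil\big)
   \quad\text{if }\F=\F_2,
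\qquad\qquad
(\lambda,j)=(s^\zeta,\ s)\quad\text{if }\F=\Q .
\]
Let $r\ge j$ and $N\ge2^{\lambda r}$. Any $N$ polynomials over $\F$, of
degree at most $r$ in at most $sr$ variables, can be preprocessed with
$N\cdot2^{\lambda r}$ operations, so that their $N$ values at any
Boolean point are computed with $N\cdot r\cdot2^{O(r/j+\lambda)}$
operations.
\end{theorem}

Such a polynomial may have more than $s^r$ monomials. The query pays
only $(1+o(1))^r$ per polynomial, once $s$ and then $r$ are large.

The proof rests on a way to multiply a stored $k\times b$ matrix by a
vector $v\in\{0,1\}^b$. The Four Russians method~\cite{ADKF} uses $b/a$
lookups per row if addresses have $a$ bits. We use $1+o(1)$ lookups per
row with $a=b^{o(1)}$. The addresses are linear functions of $v$ in one
characteristic, while the table entries are combined in another.

\paragraph{Origin of the ideas.}
The polynomials in our reductions are those of \cite{AWY}, and a
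simplified form of those of \cite{AW,ACW}. Complementary matrices with
low rank in two characteristics come from Frankl and Wilson~\cite{FW};
see also \cite{BBR,Gro}. They were used for nonlinear index coding by
Lubetzky and Stav~\cite{LS}, and for private information retrieval in
\cite{Efr,DG}, where local changes of characteristic are known as share
conversion~\cite{BIKO}. Writing the identity as a low-rank matrix plus
corrections that are free in another characteristic is also an idea of
the recent work on integer multiplication~\cite{OAI}. Sharing
correction terms along lines was suggested to us by coded
caching~\cite{MN}, and by the thin matrix products of Alman and
Vassilevska Williams~\cite{AV}. Larsen and Williams~\cite{LW} gave an
earlier, amortized use of the polynomial method online. Our
contribution is the lookup schemes of \S\ref{sec:schemes} and their use
for single queries.

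\paragraph{Organization.}
We go through Figure~\ref{fig:map} from the leaves to the root.
Sections~\ref{sec:ann} and~\ref{sec:pm} reduce the two search problems
to polynomial evaluation. In \S\ref{sec:eval}, we define lookup schemes
and derive Theorem~\ref{thm:eval} from them. The schemes are built in
\S\ref{sec:schemes}. Throughout, we may assume $\eta,\zeta\le\frac12$
and that $n$ is large.

\section{Near Neighbor to Polynomial Evaluation}\label{sec:ann}

Let $p\in\{1,2\}$, and let $R$ be the query radius. We first turn
points into bits by stable projections, as in \cite{DIIM}. Let $g$ have
independent coordinates with characteristic function $e^{-|t|^p}$, and
let $U$ be uniform in $[0,2)$. Hash a point $y$ to
$\lfloor \ip gy/R+U\rfloor\bmod2$. Given $z=\ip{g}{y-y'}/R$, the points
$y$ and $y'$ get different bits with probability
\[
\mathrm{dist}(z,2\mathbb Z)=\frac12-\frac4{\pi^2}
   \sum_{i\ge1\text{ odd}}\frac{\cos(\pi iz)}{i^2}.
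\]
Hence points at distance $u$ get different bits with probability
\[
\varphi(u)=\frac12-\frac4{\pi^2}\sum_{i\ge1\text{ odd}}
   \frac{e^{-(\pi iu/R)^p}}{i^2}.
\]
This function is increasing, and the term $i=1$ shows that
$\varphi((1+\eps)R)-\varphi(R)=\Omega(\eps)$. Choose a power of two
$\delta\le\frac12$ such that $\gamma=\delta^3$ satisfies
$\gamma=\Theta(\eps)$ and $3\gamma\le\varphi((1+\eps)R)-\varphi(R)$.

\begin{reduction}\label{red:ann}
Let $\ell$ be large in terms of $\eps$, and put $G=2^\ell\le n$. A near
neighbor query reduces, with error probability at most $G^{-2}$, to
evaluating $O(1/\eps)$ families of $\lceil n/G\rceil$ rational
polynomials at one Boolean point. The polynomials have degree at most
$200\ell/\delta$ and $8\ell/\gamma^2$ variables. The expected
additional query time is $O(d\,(n/G+G))$.
\end{reduction}

\begin{proof}
Draw $m=8\ell/\gamma^2$ independent hash functions, and let
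$x\in\{0,1\}^m$ be the bits of the query. Fix a database point $y$, and
let $\varphi_y$ be the value of $\varphi$ at its distance from the
query. Put $\Sigma=\{\delta,2\delta,4\delta,\dots,\frac12\}$. For
$\sigma\in\Sigma\cup\{\gamma\}$, let $X_\sigma$ be the fraction of the
first $8\ell/\sigma^2$ bits on which $y$ and the query differ. This is
an affine function of $x$.

Call $y$ \emph{typical} if $|X_\sigma-\varphi_y|<\sigma/2$ for all
these $\sigma$. By Hoeffding's inequality, each condition fails with
probability at most $2e^{-4\ell}$. So $y$ is typical with probability
at least $1-G^{-2}$.

We use one family of polynomials for each multiple $\tau$ of $\gamma$
in $[0,\varphi((1+\eps)R)]$. For $\sigma\in\Sigma$, consider the
multiples of $\sigma^2/(8\ell)$ in $[\tau-3\sigma,\tau+3\sigma]$. Let
$F_\sigma$ be the interpolating polynomial that is $1$ at those which
are at most $\tau+\sigma/2$, and $0$ at the others. Its degree is at
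most $48\ell/\sigma$.

Let $C$ be the Chebyshev polynomial of degree $(\ell+1)/\delta$. It is
bounded by $1$ on $[-1,1]$. For $z\ge1+\delta^2$,
\[
C(z)\ \ge\ \tfrac12\big(z+\sqrt{z^2-1}\big)^{(\ell+1)/\delta}
\ \ge\ \tfrac12(1+\delta)^{(\ell+1)/\delta}\ \ge\ G.
\]
Define
\[
P_{y,\tau}(x)=\bigg(C\Big(1+\frac{\tau-\gamma/2-X_\gamma}{\delta}\Big)
   \prod_{\sigma\in\Sigma}F_\sigma(X_\sigma)\bigg)^2 .
\]
This polynomial is nonnegative and has degree at most $200\ell/\delta$.
For a typical $y$, we distinguish three cases.
\begin{enumerate}
\item $\varphi_y\ge\tau+\delta$. Some $\sigma\in\Sigma$ has
  $\sigma\le\varphi_y-\tau\le2\sigma$. Then $F_\sigma(X_\sigma)=0$, so
  $P_{y,\tau}(x)=0$.

\item $\tau\le\varphi_y<\tau+\delta$. Every $F_\sigma(X_\sigma)$ is $0$
  or $1$, and the argument of $C$ lies in $[-1,1]$. So
  $P_{y,\tau}(x)\le1$.

\item $\tau-3\gamma\le\varphi_y\le\tau-2\gamma$. Since
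  $3\gamma\le\delta$, every $F_\sigma(X_\sigma)$ is $1$. The argument
  of $C$ is at least $1+\gamma/\delta=1+\delta^2$. So
  $P_{y,\tau}(x)\ge G^2$.
\end{enumerate}

Split the database into $\lceil n/G\rceil$ groups of at most $G$
points. In family $\tau$, the polynomial of a group is the sum of
$P_{y,\tau}$ over its points. The query flags a group if its value
exceeds $G$ in some family. It then scans the flagged groups, and stops
at the first point within distance $(1+\eps)R$.

If $y$ is within distance $R$, then case 3 applies to it for some
$\tau$. So its group is flagged whenever $y$ is typical. A group with
no point within $(1+\eps)R$ has $\varphi_y\ge\tau$ for all its points
and all $\tau$. By cases 1 and 2, it is flagged only if it contains an
atypical point, which has probability at most $1/G$. The expected
number of points scanned is therefore $O(n/G+G)$.
\end{proof}

We now derive Theorem~\ref{thm:ann}. Apply Theorem~\ref{thm:eval} over
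$\Q$, with $\zeta/3$ in place of $\zeta$, and with
\[
s=\gamma^{-2},\qquad \lambda=s^{\zeta/3},\qquad
\ell=\Big\lfloor\frac{\eta\,\delta\lg n}{400\lambda}\Big\rfloor,\qquad
r=\frac{200\ell}{\delta},\qquad N=\lceil n/G\rceil .
\]
There are at most $sr$ variables, and $2^{\lambda r}\le n^{\eta/2}\le N$.
Expanding one $P_{y,\tau}$ into multilinear monomials takes
$2^{O(r\lg s)}\le2^{\lambda r}$ operations. After clearing
denominators, the coefficients are integers of $\lg^{O(1)}n$ bits. So
are all numbers in the data structure, by the remark that closes
\S\ref{sec:eval}. This gives the bounds on space and preprocessing.

For small $\eps$, we have
$2^{O(r/s)}=2^{O(\ell\gamma^{5/3})}\le G^{1/4}$. A query therefore
takes expected time $O(dn/\sqrt G)$. Finally,
$\ell/2=\Omega(\eta\,\eps^{1/3+2\zeta/3})\lg n$, which exceeds
$\eps^{1/3+\zeta}\lg n$ when $\eps$ is small enough.

\section{Partial Match to Polynomial Evaluation}\label{sec:pm}

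\begin{reduction}\label{red:pm}
Let $G=2^\ell\le n$. A partial match query reduces, with error
probability at most $1/n$, to evaluating $\lceil\lg n\rceil$ families
of $\lceil n/G\rceil$ polynomials over $\F_2$ at one point. The
polynomials have degree at most $2\ell$ and $2d$ variables. The
expected additional query time is $O(d\,(G+\frac nG\lg n))$.
\end{reduction}

\begin{proof}
For $i\in[d]$ and $\beta\in\{0,1\}$, let $x_{i,\beta}=1$ if the $i$th
symbol of the pattern is $1-\beta$, and let $x_{i,\beta}=0$ otherwise.
A string $y$ matches exactly when $x_{i,y_i}=0$ for all $i$. Split the
database into groups of at most $G$ strings, and give each group the
polynomial
\[
\sum_{y\text{ in the group}}\xi_y\prod_{l=1}^{2\ell}
   \Big(1+\sum_{i=1}^d\xi_{y,l,i}\,x_{i,y_i}\Big),
\]
where the $\xi$'s are independent random bits.

The product is $1$ if $y$ matches. Otherwise, it is $1$ with
probability $G^{-2}$. So the polynomial evaluates to $1$ with
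probability $\frac12$ if the group contains a match, and with
probability at most $1/G$ if it does not. Take $\lceil\lg n\rceil$
independent families. The query scans the groups that evaluate to $1$
in some family, and stops at the first match.
\end{proof}

To derive Theorem~\ref{thm:pm}, apply Theorem~\ref{thm:eval} over
$\F_2$, with $\zeta/2$ in place of $\zeta$, and with
\[
s=\lceil c^2\rceil,\qquad \lambda=\lg^{1+\zeta/2}s,\qquad
\ell=\Big\lfloor\frac{\eta\lg n}{4\lambda}\Big\rfloor,\qquad
r=2\ell,\qquad N=\lceil n/G\rceil .
\]
The upper bound on $c$ gives $\lambda=O(\lg^{5/12}n)$ and
$\ell=\Omega(\lg^{7/12}n)$. So $\lambda$, $j$ and $\lg d$ are all
$o(\ell)$. For large $c$, we have $2d/r\le8c\lambda/\eta\le s$. Also,
$2^{\lambda r}\le n^{\eta/2}\le N$.

Expanding the polynomials and preprocessing them takes time
$n^{1+\eta/2+o(1)}$. A query takes expected time
$n\cdot2^{-\ell+O(\ell/\lg s)+o(\ell)}$. For large $c$, this is
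$O(n2^{-\ell/2})$, and $\ell/2\ge\lg n/\lg^{1+\zeta}c$.

\section{Polynomial Evaluation to Lookup Schemes}\label{sec:eval}

A \emph{lookup scheme} over $\F$ for length $b$, with $k$ rows,
$t\ge k$ tables and $a$ address bits, consists of maps
\[
\alpha_e:\{0,1\}^b\to\{0,1\}^a,\qquad
D_e:\{0,1\}^a\to\F^k\otimes\F^b\quad(e\in[t]),\qquad
Q:\{0,1\}^b\to\F^{k\times t}.
\]
Writing $\one_i$ for the $i$th unit vector, we require that for all
$v\in\{0,1\}^b$ and $i\in[k]$,
\begin{equation}\label{eq:scheme}
\sum_e Q(v)_{ie}\,D_e(\alpha_e(v))=\one_i\otimes v .
\end{equation}

To store a matrix $M\in\F^{k\times b}$, we fill the tables
$T_e[\alpha]=\ip{M}{D_e(\alpha)}$. By \eqref{eq:scheme}, we obtain $Mv$
by reading one entry $T_e[\alpha_e(v)]$ of each table and applying
$Q(v)$. Conversely, tables that are linear in $M$ and recover every
$Mv$ in this way define a scheme.

The \emph{overhead} of a scheme is $t/k$, and its \emph{weight} is
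$z=\lg b+\lg t+a$. It is \emph{explicit} if its maps can be evaluated
in time $2^{O(z)}$. In \S\ref{sec:schemes}, we prove:

\begin{lemma}\label{lem:Q}
For large $b$, there is an explicit scheme over $\Q$ with overhead at
most $1+1/b$ and weight $b^{o(1)}$.
\end{lemma}

\begin{lemma}\label{lem:F2}
Fix $\zeta>0$. For large $b$, there is an explicit scheme over $\F_2$
with overhead at most $1+1/\lg b$ and weight at most $\lg^{1+\zeta}b$.
\end{lemma}

An overhead close to $1$ matters because we take tensor powers. The
tensor product of $K$ instances of \eqref{eq:scheme} reads
\begin{equation}\label{eq:power}
\sum_{e_1,\dots,e_K}\ \prod_{l=1}^K Q(v_l)_{i_le_l}\ \cdot\
   \bigotimes_{l=1}^K D_{e_l}(\alpha_{e_l}(v_l))
=\one_{(i_1,\dots,i_K)}\otimes(v_1\otimes\dots\otimes v_K).
\end{equation}
So a $k^K\times b^K$ matrix can be multiplied by
$v_1\otimes\dots\otimes v_K$ with one lookup in each of $t^K$ tables,
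using addresses of $Ka$ bits. The decoder is
$Q(v_1)\otimes\dots\otimes Q(v_K)$. Applying it one factor at a time
takes $O(Kk\,t^K)$ operations.

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
Split the variables into $u=\lceil r/j\rceil$ blocks of at most $sj$
variables, and put $b=sj+1$. Let $w_i\in\{0,1\}^b$ consist of a
constant $1$ and the variables of block $i$, padded with zeros.

A \emph{profile} is a tuple $(n_1,\dots,n_u)$ of positive integers with
sum $2u$. There are at most $4^u$ profiles. To each, we associate the
vector
\[
w_1^{\otimes jn_1}\otimes\dots\otimes w_u^{\otimes jn_u},
\]
which has $K=2uj\le4r$ factors. Suppose a monomial has degree $r_i$ in
block $i$, with $\sum_ir_i\le r$. Then
$\sum_i(\lfloor r_i/j\rfloor+1)\le2u$, so some profile has
$jn_i\ge r_i$ for all $i$. The monomial is a coordinate of the vector
of that profile. Assign every monomial to one such coordinate. The list
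of $N$ values is now a sum, over the profiles, of a fixed $N\times b^K$
matrix times the vector of the profile.

Take the scheme of Lemma~\ref{lem:Q}, or that of Lemma~\ref{lem:F2}
with $\zeta/2$. Its overhead is at most $1+1/j$. Since $b\le s^2+1$,
its weight $z$ is $o(\lambda)$ as $s$ grows. In particular,
$k^K\le2^{\lambda r}\le N$. Cut each matrix into at most $2N/k^K$
pieces of $k^K$ rows, padding with zeros, and store each piece
according to \eqref{eq:power}. Computing every table entry from its
definition takes $N\cdot2^{O(zK)}\le N\cdot2^{\lambda r}$ operations in
total.

A query first computes the addresses and the decoder of each $w_i$, in
time $r\cdot2^{O(z)}$. The lookups and the decoding then cost
\[
4^u\cdot\frac{2N}{k^K}\cdot O(Kk\,t^K)
\ \le\ O(Nr)\cdot2^z\cdot4^u\,(1+1/j)^{2uj}
\ \le\ N\cdot r\cdot2^{O(r/j+\lambda)} . \qedhere
\]
\end{proof}

When $\F=\Q$ and $s$ is constant, the scheme involves a fixed finite
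set of rationals. If the polynomials have integer coefficients, we can
clear denominators and work with integers that are only $O(r)$ bits
longer than those coefficients.

\section{Construction of the Lookup Schemes}\label{sec:schemes}

Both constructions follow one plan. Each row gets a table, addressed by
a short sketch of $v$ that is specific to the row. Taken together, the
entries read from these tables apply to column $c$ of $M$ a multiple of
$v_cI$, plus an error matrix of low rank. Since the rank is low, a few
more tables suffice to cancel the errors of all the columns.

We use two standard facts. First, an integer-valued function on a
Boolean cube that agrees with a real polynomial of degree $r$ has a
multilinear expansion of degree at most $r$ with integer coefficients.
This follows by M\"obius inversion, and it lets us reduce such a
function modulo $2$ without raising its degree.

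Second, let $P$ be a power of two and $y\ge0$ an integer. By Lucas'
theorem, $\binom y{P-1}$ is odd exactly when $y\equiv-1\pmod P$, and
$\binom yP\equiv\lfloor y/P\rfloor\pmod2$.

\subsection{A Pair of Matrices}

The following is a form of the Frankl--Wilson
construction~\cite{FW,BBR}.

\begin{lemma}\label{lem:fw}
Let $\mu=\lfloor(\ell+1)^{2\sqrt\ell}\rfloor$. There are symmetric
matrices $A$ over $\F_2$ and $L$ over $\Q$, indexed by $\{0,1\}^\ell$,
such that:
\begin{enumerate}
\item both have unit diagonal and rank at most $\mu$;
\item for $x\ne y$, at least one of $A(x,y)$ and $L(x,y)$ is zero;
\item for any prime $q>\ell$, the matrix $L$ can be reduced modulo $q$,
  and the result has rank at most $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a power of two $P$ with $\sqrt\ell\le P<2\sqrt\ell$, and let
$\Delta$ be the Hamming distance between $x$ and $y$. Set
\[
A(x,y)=\binom{\Delta+P-1}{P-1}\bmod2,\qquad\qquad
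L(x,y)=\prod_{i=1}^{\lfloor\ell/P\rfloor}\Big(1-\frac\Delta{iP}\Big).
\]
Then $A(x,y)=1$ exactly when $P$ divides $\Delta$, while $L(x,y)=0$
when $\Delta$ is a positive multiple of $P$. Every row of either matrix
is a polynomial of degree at most $2\sqrt\ell$ in $y$, and there are at
most $\mu$ multilinear monomials of such degree. The denominators $iP$
are at most $\ell$, so they are invertible modulo $q$.
\end{proof}

\subsection{A Scheme over the Rationals}

We now prove Lemma~\ref{lem:Q}. Take a prime $q$ with
$b^3\le q\le2b^3$, and apply Lemma~\ref{lem:fw} with
$\ell=\lceil\lg q\rceil$. Then $\mu=b^{o(1)}$. Label the elements of
$\F_q$ by distinct strings in $\{0,1\}^\ell$, and identify the $b$
columns with distinct elements of $\F_q$. Fix factorizations
\[
A(x,y)=\ip{f_x}{f'_y}\text{ over }\F_2,\qquad
L(x,y)=\ip{u_x}{u'_y}\text{ over }\Q,\qquad
L(x,y)=\ip{g_x}{g'_y}\text{ over }\F_q,
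\]
all with vectors of dimension $\mu$.

\paragraph{Rows and lines.}
The rows are the points $\theta\in\F_q^\mu$, so $k=q^\mu$. For a column
$c$, write $\theta_c=\ip\theta{g'_c}\in\F_q$. A \emph{$c$-line} is a
line in direction $g_c$. Since $L(c,c)=1$, the value $\theta_c$ runs
through $\F_q$ exactly once along a $c$-line. If $c'\ne c$ and
$A(c,c')=1$, then $L(c,c')=0$, so $\theta_{c'}$ is constant along every
$c$-line.

\paragraph{Addresses.}
For a row $\theta$, and for the $c$-line $\Lambda$ through it, define
\[
X_\theta=\sum_{c'}v_{c'}\,f'_{c'}\otimes f'_{\theta_{c'}}
   \ \in\F_2^{\mu\times\mu},
\qquad\qquad
\beta_{c,\Lambda}=\sum_{c'\ne c}v_{c'}\,A(c,c')\,f'_{\theta_{c'}}
   \ \in\F_2^\mu .
\]
By the previous paragraph, $\beta_{c,\Lambda}$ does not depend on the
choice of $\theta\in\Lambda$. For every $y\in\F_q$, we have
\begin{equation}\label{eq:share}
\ip{f_c\otimes f_y}{X_\theta}
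=v_c\,A(y,\theta_c)+\ip{f_y}{\beta_{c,\Lambda}} .
\end{equation}

\paragraph{Tables.}
Let $\Lambda_c(\theta)$ be the $c$-line through $\theta$. Each row
$\theta$ has one table, which is read at $X=X_\theta$:
\[
H_\theta[X]=\sum_c\ \sum_{\theta'\in\Lambda_c(\theta)}
   L(\theta_c,\theta'_c)\,
   (-1)^{\ip{f_c\otimes(f_{\theta_c}+f_{\theta'_c})}{X}}\,M_{\theta',c}.
\]
Each column $c$ and $c$-line $\Lambda$ have $\mu$ tables, which are
read at $\beta=\beta_{c,\Lambda}$. They hold the coordinates of the
vector
\[
Z_{c,\Lambda}[\beta]=\sum_{\theta'\in\Lambda}
   (-1)^{\ip{f_{\theta'_c}}{\beta}}\,M_{\theta',c}\;u'_{\theta'_c}.
\]

\paragraph{Decoding.}
We claim that
\begin{equation}\label{eq:decode}
2\,(Mv)_\theta=H_\theta[X_\theta]
 -\sum_c(-1)^{\ip{f_c\otimes f_{\theta_c}}{X_\theta}}
   \big\langle u_{\theta_c},\,
   Z_{c,\Lambda_c(\theta)}[\beta_{c,\Lambda_c(\theta)}]\big\rangle .
\end{equation}
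To check this, fix $c$ and $\theta'\in\Lambda_c(\theta)$. By
\eqref{eq:share} with $y=\theta'_c$, the coefficient of $M_{\theta',c}$
on the right-hand side is
\[
L(\theta_c,\theta'_c)\cdot
(-1)^{\ip{f_c\otimes(f_{\theta_c}+f_{\theta'_c})}{X_\theta}}\cdot
\Big(1-(-1)^{v_cA(\theta'_c,\theta_c)}\Big).
\]
If $\theta'\ne\theta$, then $\theta'_c\ne\theta_c$, so the first or the
last factor vanishes. If $\theta'=\theta$, the coefficient is
$1-(-1)^{v_c}=2v_c$. No other entries of $M$ appear, which proves
\eqref{eq:decode}.

There are $t=k+b\mu\cdot k/q\le(1+1/b)k$ tables, and addresses have at
most $\mu^2$ bits. The weight is $O(\mu\lg q+\mu^2)=b^{o(1)}$. All maps
can be evaluated in time polynomial in $k$. This proves
Lemma~\ref{lem:Q}.

\subsection{One Round in Characteristic Two}

Over $\F_2$, we reach a much smaller weight by shortening the addresses
in rounds. A round can be repeated because its tables are polynomials
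of constant degree in their addresses.

\begin{lemma}\label{lem:round}
Fix a power of two $P\ge8$. For large $h$, there is a scheme over
$\F_2$ for length $b=2^{Ph/2}$ such that:
\begin{enumerate}
\item $b\le k\le2^{O(h)}$, the overhead is at most $1+2^{-Ph/4}$, and
  $a<2^{2h}$;
\item each $D_e$ is a polynomial map of degree at most $P$;
\item $Q(v)=[\,I_k\mid Q_0\,]$, for a matrix $Q_0$ independent of $v$.
\end{enumerate}
The addresses, $Q_0$, and the coefficients of the $D_e$ can be computed
in time $2^{O(h)}$.
\end{lemma}

\begin{proof}
Put $S=2P-1$. Fix $\nu>0$ so small that there are at most $2^{h/2}$
multilinear monomials of degree at most $P\nu h$ in $Sh$ variables.

We need sets $I_1,\dots,I_b\subseteq[B]$ of size $Sh$, with pairwise
intersections at most $\nu h$, where $B=O(h)$. This is a
Nisan--Wigderson design~\cite{NW}. A random set of size $Sh$ meets a
given one in more than $\nu h$ elements with probability at most
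$2^{Sh}(Sh/B)^{\nu h}$. That is below $1/b$ if $B/h$ is a large
constant, so the sets can be chosen greedily.

The rows are the points $\theta\in\{0,1\}^B$. For a column $c$, cut the
restriction of $\theta$ to $I_c$ into $S$ \emph{symbols} of $h$ bits.
Let $y_c(\theta)\in\{0,1\}^{S2^h}$ be the concatenation of the $S$ unit
vectors that encode these symbols. A \emph{$c$-cube} is a set of rows
obtained by fixing all coordinates outside $I_c$. For $\theta,\theta'$
in one $c$-cube, the integer $\ip{y_c(\theta)}{y_c(\theta')}$ counts
the positions at which their symbols agree. Put
\[
L_c(\theta,\theta')=\binom{\ip{y_c(\theta)}{y_c(\theta')}}{P-1}\bmod2,
\qquad\qquad F(y)=\binom yP\bmod2 .
\]
Thus $L_c(\theta,\theta')=1$ exactly when $\theta=\theta'$, or when the
number of agreements is $P-1$. The function $F$ has period $2P$, and
$F(y+P)=F(y)+1$.

Over the integers, define
\[
X(\theta)=\sum_{c}v_{c}\,y_{c}(\theta),\qquad
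\beta_c(\theta)=X(\theta)-v_c\,y_c(\theta),\qquad
\sigma_c(\theta,\theta')=(P-1)v_c+\ip{y_c(\theta')}{\beta_c(\theta)}.
\]
Over $\F_2$, with $\theta'$ ranging over the $c$-cube of $\theta$,
define
\begin{align*}
H(\theta)&=\sum_c\sum_{\theta'}L_c(\theta,\theta')\,
   F\big(\ip{y_c(\theta')}{X(\theta)}\big)\,M_{\theta',c},\\
E_c(\theta)&=\sum_{\theta'}L_c(\theta,\theta')\,
   F\big(\sigma_c(\theta,\theta')\big)\,M_{\theta',c}.
\end{align*}
The two arguments of $F$ differ by
$v_c\big(\ip{y_c(\theta)}{y_c(\theta')}-(P-1)\big)$. When
$L_c(\theta,\theta')=1$, this difference is $Pv_c$ for
$\theta'=\theta$, and $0$ otherwise. Hence
\begin{equation}\label{eq:round}
(Mv)_\theta=H(\theta)+\sum_cE_c(\theta).
\end{equation}

\emph{Row tables.} Each row has a table for $H(\theta)$. Its address is
the binary representation of $X(\theta)\bmod2P$. Modulo $2P$, each
argument of $F$ in $H(\theta)$ is a nonnegative integer combination of
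address bits. So the table has degree at most $P$ in its address.

\emph{Cube tables.} Fix $c$ and a $c$-cube, and regard the $Sh$ free
bits of $\theta$ as variables. For $c'\ne c$, the vector
$y_{c'}(\theta)$ depends on at most $\nu h$ of them. So each coordinate
of $\beta_c(\theta)$ is an integer polynomial of degree at most
$\nu h$. It follows that, for fixed $v$ and $\theta'$, the function
$F(\sigma_c(\theta,\theta'))$ has degree at most $P\nu h$. Furthermore,
$L_c(\theta,\theta')$ is a sum of functions that each depend on $P-1$
symbols of $\theta$.

On this cube, $E_c$ therefore lies in the space $W$ spanned by the
products of a function of $P-1$ symbols with a monomial of degree at
most $P\nu h$. This space does not depend on $v$ or $M$, and
\[
\dim W\le2^S\cdot2^{(P-1)h}\cdot2^{h/2}.
\]
Choose $\dim W$ points of the cube whose values determine a function in
$W$, and give each chosen point $\theta$ a table for $E_c(\theta)$. All
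other values of $E_c$ on the cube are fixed linear combinations of
these. With \eqref{eq:round}, this gives a decoder of the required
form.

The address of a cube table consists of $v_c$ and the coefficients of
$\beta_c$ on the cube, modulo $2P$. As before, each
$\sigma_c(\theta,\theta')$ is congruent to a nonnegative integer
combination of address bits, so the table has degree at most $P$.

\emph{Counting.} For large $h$, every address has at most
$1+S2^h\cdot2^{h/2}\lg(2P)<2^{2h}$ bits. The number of cube tables is
at most
\[
b\cdot\frac k{2^{Sh}}\cdot\dim W\ \le\ k\cdot2^S\cdot2^{-(P-1)h/2}
\ \le\ k\cdot2^{-Ph/4}.
\]
Every step above takes time $2^{O(h)}$.
\end{proof}

\subsection{Iterating the Round}

We now prove Lemma~\ref{lem:F2}. Let $(\alpha_e,D_e,Q)$ be a scheme
from Lemma~\ref{lem:round}, with $k$ rows and $t$ tables. Let
$\bar\alpha_e(v)$ be the address $\alpha_e(v)$ preceded by a $1$, and
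padded to length $2^{2h}$. Since $D_e$ has degree at most $P$, there is
a linear map $\widehat D_e$ with
$D_e(\alpha_e(v))=\widehat D_e\,\bar\alpha_e(v)^{\otimes P}$.

Suppose we also have a scheme for length $2^{2h}$, with parameters
$k',t',a'$. Its $P$th power \eqref{eq:power}, with all factors equal to
$w$, gives maps that satisfy
\[
\sum_{e'}Q'(w)_{i'e'}\,D'_{e'}(\alpha'_{e'}(w))
   =\one_{i'}\otimes w^{\otimes P}.
\]
We compose the two. The rows are the pairs $(i',i)$, and the tables are
the pairs $(e',e)$. Table $(e',e)$ has address
$\alpha'_{e'}(\bar\alpha_e(v))$ and map
$(I\otimes\widehat D_e)\circ D'_{e'}$. Its coefficient in row $(i',i)$
is $Q'(\bar\alpha_e(v))_{i'e'}\cdot Q(v)_{ie}$. Summing first over
$e'$, the left-hand side of \eqref{eq:scheme} becomes
\[
\sum_eQ(v)_{ie}\;\one_{i'}\otimes
   \widehat D_e\,\bar\alpha_e(v)^{\otimes P}
=\one_{i'}\otimes\one_i\otimes v .
\]
So we obtain a scheme for length $2^{Ph/2}$, with $k(k')^P$ rows,
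$t(t')^P$ tables and $Pa'$ address bits.

Fix a large power of two $P$, and put
\[
h_0=\Big\lceil\frac{12}{P}\lg\lg b\Big\rceil,\qquad h_i=(P/4)^i\,h_0 .
\]
Start with Lemma~\ref{lem:round} for $h_0$. For $i=1,2,\dots$, compose
Lemma~\ref{lem:round} for $h_i$ with the scheme built so far. The
lengths fit, because $2h_i=Ph_{i-1}/2$. Stop at the least $J$ with
$(P/4)^J\ge\lg b$. The length is then at least $b$, and we pad $v$ with
zeros.

The final parameters satisfy
\begin{align*}
a&\le P^J\,2^{2h_0}=O\big(P^J\lg^{24/P}b\big),\\
\lg t&\le\sum_{i=0}^JP^{J-i}\cdot O(h_i)=O\big(P^J\lg\lg b\big),\\
\ln\frac tk&\le\sum_{i=0}^JP^{J-i}\,2^{-Ph_i/4}\le\frac{2P^J}{\lg^3b}.
\end{align*}
By the choice of $J$, we have $P^J\le P\cdot(\lg b)^{\lg P/(\lg P-2)}$,
and this exponent tends to $1$ as $P$ grows. If $P$ is large in terms
of $\zeta$, and $b$ is large, then the weight is at most
$\lg^{1+\zeta}b$ and the overhead is at most $1+1/\lg b$.

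Evaluating an entry of the composed maps takes $O(P^J)$ steps of the
recursion, each on objects of size polynomial in the final $t$. So the
scheme is explicit. This proves Lemma~\ref{lem:F2}, and completes the
proofs of Theorems~\ref{thm:ann}, \ref{thm:pm} and~\ref{thm:eval}.

\subsection{Storing the Vector Instead of the Matrix}\label{sec:linear}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Apply Lemma~\ref{lem:round} with $P=8$, and with $h=\Theta(\lg n)$
small enough that $t\le\sqrt n$. Then $b=2^{4h}\le\sqrt n$. Cut $A$
into blocks $A_{IJ}$ of size $k\times b$, and $x$ into blocks $x_J$ of
length $b$, padding with zeros. Let $T^{IJ}_e$ be the tables of
$A_{IJ}$. They depend only on $A$, so the query algorithm knows them.
We store:
\begin{itemize}
\item the addresses $\alpha_e(x_J)$, for every $J$ and every $e\le k$;
\item the bits $\sum_JT^{IJ}_e[\alpha_e(x_J)]$, for every $I$ and every
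  $e>k$.
\end{itemize}
This takes $O(k\cdot\frac nb\cdot2^{2h}+n^22^{-2h})=O(n^22^{-2h})$
bits.

Consider row $i$ of block $I$. The decoder $[\,I_k\mid Q_0\,]$ is the
same for all $J$. So the answer is $\sum_JT^{IJ}_i[\alpha_i(x_J)]$,
plus a fixed linear combination of the bits stored for $I$. The query
reads those bits and the addresses $\alpha_i(x_J)$, which takes
$O(t+\frac nb\cdot2^{2h})=O(n2^{-2h})$ probes. Since
$2^{2h}=n^{\Omega(1)}$, the upper bound follows.

The lower bound is the usual counting argument. A linear data structure
with at most $n^2/2$ bits and $\tau$ probes is a factorization $A=BC$,
where $C$ has at most $n^2/2$ rows and each row of $B$ has at most
$\tau$ nonzero entries. At most $2^{n^3/2}\cdot n^{2\tau n^2}$ matrices
have one. For $\tau\le n/(8\lg n)$, this is a vanishing fraction of all
$2^{n^3}$ matrices.
\end{proof}

\section{Conclusion}

One lookup primitive has carried the offline bounds for two basic
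search problems over to single queries. We close with four remarks.

{\bf 1.} Theorem~\ref{thm:eval} knows nothing about the origin of its
polynomials. Other batch algorithms that evaluate low-degree
polynomials at Boolean points are natural candidates for the same
treatment.

{\bf 2.} Lower bounds for hashing and for linear data structures are
often read as evidence about the cell-probe model. By
Theorems~\ref{thm:ann} and~\ref{thm:linear}, both kinds can be off by a
polynomial factor.

{\bf 3.} The results are asymptotic. Our constants are large, and we
improve on hashing only when $\eps$ is very small. We do not know
whether hashing is optimal for approximation $2$.

{\bf 4.} A scheme over $\Q$ with polylogarithmic weight and overhead
$1+1/b$ would replace the loss $\eps^{o(1)}$ in Theorem~\ref{thm:ann}
by a power of $\lg(1/\eps)$. We leave its existence open.

\appendix

\section{Catalog of Problems}\label{app:catalog}

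The search structures run on a RAM with $\Theta(\lg n)$-bit words.
Probabilities and expectations are over the random choices made in
preprocessing, for any query fixed independently of them.

\paragraph{Approximate near neighbor.}
We store $n$ points of $\ell_p^d$ and a radius $R$. If a stored point
lies within distance $R$ of the query, we must return a stored point
within distance $(1+\eps)R$. As in \cite{DIIM}, sampling projections
and arithmetic on coordinates have unit cost. We use these operations
only to compute hash bits and distances. The Hamming cube is a special
case of $\ell_1$. Approximate \emph{nearest} neighbor search reduces to
this problem with polylogarithmic overhead~\cite{HIM}.

\paragraph{Partial match.}
We store $n$ strings from $\{0,1\}^d$. A query is a pattern in
$\{0,1,\star\}^d$. We must return a stored string that agrees with the
pattern at all positions without a star, or report that none exists.
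Our structure never returns a wrong string.

\paragraph{Linear problems.}
A matrix $A$ over $\F_2$ is fixed in advance. The data is a vector $x$,
and query $i$ asks for $(Ax)_i$. Computation is free, and we count only
the stored bits and the probes. A data structure is \emph{linear} if
each stored bit is a linear function of $x$, and each answer is the sum
of a fixed set of stored bits.

\end{document}
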